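\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[margin=22mm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
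\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{The Shimura correspondence in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
    In characteristic two there is no metaplectic double cover of the symplectic group, but there is a Jacobi group.
    We prove that its representations and automorphic forms with a nontrivial central character are equivalent to those of the odd special orthogonal groups, in every degree and with coefficients in any $\Z[1/2]$-algebra.
    We determine the effect of this correspondence on levels, and obtain in degree one a theory of newforms with multiplicity one.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection*{Background \& Main results}
The correspondence discovered by Shimura \cite{shi} in 1973 relates modular forms of half-integral and of integral weight.
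Kohnen \cite{koh} turned it into an isomorphism at level one, and Kohnen \cite{kohnew} and Ueda \cite{ued} developed theories of newforms adapted to it.
Recently Ishimoto \cite{ish}, after Roberts--Schmidt \cite{rs}, found the local form of those theories over $p$-adic fields with $p$ odd.
The prime $2$ is exceptional in this subject, because the metaplectic cover does not split over $\SL_2(\Z_2)$.
One remedy is to work with Jacobi forms, which are equivalent to forms of half-integral weight but live on a group defined over $\Z$ \cite{ez,bs}.
In that language Skoruppa--Zagier \cite{sz} obtained a Shimura correspondence and a theory of newforms for every index.

After Waldspurger \cite{wal}, the Shimura correspondence is understood as a relation between the genuine representations of $\Mp_{2n}$ and the representations of all the forms of $\SO_{2n+1}$.
Over $p$-adic fields, Gan--Savin \cite{gs1} gave a bijection of irreducible representations.
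Equivalences of categories were obtained by comparing Hecke algebras, for two Bernstein blocks by Gan--Savin \cite{gs2} and Takeda--Wood \cite{tw}, and for all blocks by Heiermann--Wu \cite{hw}.
Over number fields, Gan--Ichino \cite{gi} and Li \cite{li} described the discrete spectrum of $\Mp_{2n}$, starting from Arthur's classification.
All these results have complex coefficients; see Trias \cite{tri} for a first step with modular coefficients.

This paper treats the extreme case of the prime $2$, namely local and global fields $F$ of characteristic two.
There the symplectic group has no nontrivial double cover, since $F$ has an odd number of roots of unity \cite{moo}.
Weil representations have been constructed for other groups \cite{wei,bla,gh,gl}, but as far as we know no Shimura correspondence has been.
We take as our object the Jacobi group $J=\Sp(W)\ltimes H(W)$ of degree $n$, where $\dim W=2n$, together with a nontrivial character $\psi$ of its center.
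It turns out that the correspondence exists, and that it is stronger than what the works above give in characteristic zero.
Let $R$ be any commutative ring in which $2$ is invertible.

\begin{theorem}[=Theorems \ref{thm:local} and \ref{thm:global}]\label{thm:intro-1}
    Let $n\geq1$.
    \begin{enumerate}[(1)]
        \item Let $F$ be a local field of characteristic two, and $\SO(V^+)$, $\SO(V^-)$ the split and the non-split form of $\SO_{2n+1}$. There is an explicit equivalence of categories of smooth representations
              \begin{equation*}
                  \cS\colon \Rep_R(\SO(V^+))\times\Rep_R(\SO(V^-))\overset{\sim}{\longrightarrow}\Rep_{R,\psi}(J),
              \end{equation*}
              compatible with Jacquet modules and parabolic induction. Its unitary version identifies the unitary duals and the discrete series.
        \item Let $F$ be a global field of characteristic two. There is an explicit $J(\A)$-equivariant isomorphism between the spaces of all smooth $R$-valued automorphic functions
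              \begin{equation*}
                  \cA_\psi(J)\cong\bigoplus_V\cS\bigl(\cA(\SO(V))\bigr),
              \end{equation*}
              where $\SO(V)$ runs over the forms of $\SO_{2n+1}$. It preserves cusp forms in both directions, and for $R=\C$ it is an isometry for the Petersson products.
    \end{enumerate}
\end{theorem}

Thus the cuspidal, residual and continuous spectra correspond with multiplicities, and so do congruences modulo any odd prime.
No trace formula and no classification of representations is used.

For a representation $\Pi$ of $J$ over a local field, let $\Pi(m)$ be the space of vectors of index $\fp^m$ (Subsection \ref{subsec:conductors}).
It is the local counterpart of a space of Jacobi forms of given index.

\begin{theorem}[=Theorems \ref{thm:level} and \ref{thm:newform}]\label{thm:intro-2}
    Let $F$ be local and let $\pi$ be a smooth representation of $\SO(V^\epsilon)$.
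    \begin{enumerate}[(1)]
        \item There are explicit lattice stabilizers $K_j^\epsilon\subset\SO(V^\epsilon)$ and functorial isomorphisms
              \begin{equation*}
                  \cS(\pi)(m)\cong\bigoplus_{0\leq j\leq m,\ j\equiv m\ (2)}\pi^{K^\epsilon_j},
              \end{equation*}
              where the term $j=0$ is omitted if $\epsilon=-$.
        \item Let $n=1$ and $R=\C$. Let $\pi$ be irreducible, and infinite-dimensional if $\epsilon=+$. Let $c$ be its conductor. If $m\geq c$ and the root number of $\pi$ is $\epsilon$, then $\cS(\pi)(m)$ has dimension $1+\lfloor(m-c)/2\rfloor$. Otherwise it is zero.
    \end{enumerate}
\end{theorem}

It follows that Jacobi forms of index one are isomorphic to unramified automorphic forms on $\SO_{2n+1}$ as Hecke modules, in every degree (Corollary \ref{cor:index}).
For $n=1$ we obtain multiplicity one for newforms of arbitrary index (Corollary \ref{cor:SZ}).
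We do not prove the uniqueness of newforms for $n\geq2$, and we make no claim in characteristic zero.

The proof of Theorem \ref{thm:intro-1} starts from the fact that the Heisenberg group is commutative in characteristic two.
Its characters above $\psi$ are characters of second degree in the sense of Weil \cite{wei}.
We show that they classify quadratic spaces of dimension $2n+1$, and that the stabilizer of one of them is $\SO(V)$, embedded in $\Sp(W)$ by the classical inseparable isogeny \cite{die}.
Over a perfect field this embedding would be a bijection.
Here $[F:F^2]=2$, and the quotient is an open subset of the space of all such characters.
The method of Mackey, in the smooth form of Bernstein--Zelevinsky \cite{bz}, then applies.
Part (2) of Theorem \ref{thm:intro-2} is reduced to a statement about an inseparable quadratic subfield of a quaternion algebra, which we prove with the Godement--Jacquet functional equation.

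\subsection*{Organization}
In \S\ref{sec:gauss} we study characters of second degree, and classify their orbits by a Gauss sum.
In \S\ref{sec:main} we introduce the Jacobi group and the functor $\cS$, state the main theorems, and compare them with the classical theory.
The local correspondence is established in \S\ref{sec:local} and the global one in \S\ref{sec:global}.
Newforms of degree one are treated in \S\ref{sec:newform}.

\subsection*{Convention \& Notation}
Throughout, $F$ is a local or a global field of characteristic two.
Its subfield $F^2$ of squares satisfies $[F:F^2]=2$.
We put $A=F$ in the local case, and $A=\A$, the ring of adeles, in the global case.
We fix a nontrivial character $\psi\colon A\to\{\pm1\}$, trivial on $F$ in the global case.
The pairing $\psi(xy)$ makes $A$ self-dual.
Every closed subgroup is the annihilator of its annihilator, and in the global case $F$ is its own annihilator.
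Signs $\pm$ are identified with $\pm1$.

When $F$ is local, the symbols $\cO$, $\fp$, $\varpi$, $q$, $\ord$ and $|\cdot|$ denote the ring of integers, its maximal ideal, a uniformizer, the order of the residue field, the valuation and the normalized absolute value.
We write $c(\psi)$ for the least $c$ with $\psi(\fp^c)=1$.

We fix a vector space $W$ of dimension $2n\geq2$ over $F$ with a nondegenerate alternating form $\pair{\ }{\ }$, and put $W_A=W\otimes_FA$.
For a subgroup $M\subset W_A$, let $M^*$ be its annihilator under $\psi(\pair{\ }{\ })$.

Unless stated otherwise, representations are smooth and have coefficients in a commutative ring $R$ containing $1/2$.
The unipotent groups that occur are locally pro-$2$, so they carry Haar measures with values in $\Z[1/2]$.
Compact adelic quotients of such groups have volume $1$.

\section{Characters of second degree and Gauss sums}\label{sec:gauss}
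This section contains the elementary facts on which the correspondence rests.

\subsection{Characters of second degree and quadratic spaces}\label{subsec:second}
We begin with the Cartier operator, in the form that we need.

\begin{lemma}\label{lem:cartier}
    There is a unique map $C\colon F\to F$ such that
    \begin{equation*}
        \psi(ax^2)=\psi(C(a)x)\qquad(a\in F,\ x\in A).
    \end{equation*}
    It is additive and surjective, and continuous if $F$ is local.
    Its kernel is $\theta F^2$ for some $\theta\in F^\times$.
\end{lemma}
\begin{proof}
    The map $x\mapsto\psi(ax^2)$ is a character of $A$, trivial on $F$ in the global case.
    This defines $C$, and shows that $C$ is additive with $C(ab^2)=C(a)b$.
    Hence $a\mapsto C(a)^2$ is an $F^2$-linear map from the plane $F$ to the line $F^2$.
    It is not zero: otherwise every square in $A$ would annihilate $F$, and so would be zero in the local case and lie in $F$ in the global case.
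    The assertions follow.
\end{proof}

Replacing $\psi(x)$ by $\psi(\theta x)$ and $\pair{\ }{\ }$ by $\theta^{-1}\pair{\ }{\ }$ does not change the pairing $\psi(\pair{\ }{\ })$.
So we assume from now on that
\begin{equation}\label{eq:normal}
    \psi(x^2)=1\quad(x\in A),\qquad\text{that is,}\qquad\operatorname{Ker}C=F^2.
\end{equation}
If $F$ is local, then $c(\psi)$ is even, because every class in $\fp^{2j}/\fp^{2j+1}$ contains a square.
Rescaling once more by a square, we assume $c(\psi)=0$ in all local statements.
They are applied to the completions of a global field after this rescaling.

Let $X=X(W)$ be the set of continuous functions $f\colon W_A\to\{\pm1\}$ such that
\begin{equation}\label{eq:second}
    f(w+w')=f(w)f(w')\psi(\pair{w}{w'}).
\end{equation}
Put $X_F=X$ if $F$ is local, and $X_F=\{f\in X\mid f|_W=1\}$ if $F$ is global.
Let $\mathcal Q$ be the set of quadratic forms on $W$ whose polar form is $\pair{\ }{\ }$.
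For $Q\in\mathcal Q$, the function $f_Q=\psi\circ Q$ lies in $X_F$.
We fix symplectic coordinates $(x_i,y_i)$ on $W$, and put $Q_0=\sum x_iy_i$ and $f_0=f_{Q_0}$.

The quotient of two elements of $X$ is a character.
Therefore
\begin{equation*}
    f^u(w)=f(w)\psi(\pair uw)
\end{equation*}
defines simply transitive actions of $W_A$ on $X$ and of $W$ on $X_F$.
We transport the topology and a Haar measure of $W_A$ to $X$.
The group $\Sp(W_A)$ acts continuously on $X$ by $f\mapsto f\circ g$.
It preserves the measure, since $f^u\circ g=(f\circ g)^{g^{-1}u}$.
Let $G_f\subset\Sp(W_A)$ be the stabilizer of $f$.

By an \emph{odd space} we mean a quadratic space of dimension $2n+1$ over $F$ such that the radical of its polar form is a line on which the quadratic form represents $1$.
Every nondegenerate quadratic space of dimension $2n+1$ is similar to an odd space.
In characteristic two, the group $\SO(V)$ of rational points of the special orthogonal group of such a space is its full isometry group.
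For $Q\in\mathcal Q$, put
\begin{equation*}
    V_Q=W\oplus F,\qquad\text{with the quadratic form}\quad(w,z)\mapsto Q(w)+z^2.
\end{equation*}
Choosing a complement to the radical shows that every odd space is isometric to some $V_Q$.

\begin{proposition}\label{prop:dictionary}
    Let $Q,Q'\in\mathcal Q$.
    \begin{enumerate}[(1)]
        \item The map $Q\mapsto f_Q$ sends $\mathcal Q$ onto $X_F$. We have $f_Q=f_{Q'}$ if and only if $Q'=Q+\ell^2$ for a linear form $\ell$ on $W$.
        \item Passing to the quotient by the radical gives a bijection from the set of isometries $V_Q\to V_{Q'}$ onto $\{g\in\Sp(W)\mid f_{Q'}\circ g=f_Q\}$.
        \item If $F$ is local, this identifies $\SO(V_Q)$ with $G_{f_Q}$ as topological groups. If moreover $\Lambda\subset W$ is a lattice with $Q(\Lambda)\subset\cO$, then $G_{f_Q}\cap\Sp(\Lambda)$ is the stabilizer of $\Lambda\oplus\cO$ in $\SO(V_Q)$.
        \item If $F$ is global, then $G_{f_Q}=\SO(V_{Q,\A})$, the adelic group, and $G_{f_Q}\cap\Sp(W)=\SO(V_Q)$.
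    \end{enumerate}
\end{proposition}
\begin{proof}
    In coordinates $w_1,\ldots,w_{2n}$ we have $Q'-Q=\sum a_iw_i^2$, and any $a_i\in F$ can occur.
    Then $f_{Q'}(w)=f_Q(w)\psi(\sum C(a_i)w_i)$.
    Since $C$ is surjective with kernel $F^2$, we obtain (1).

    An isometry $V_Q\to V_{Q'}$ preserves the radical and fixes $(0,1)$, as $z^2=1$ forces $z=1$.
    So it has the form $(w,z)\mapsto(gw,z+\ell(w))$, where $g\in\Sp(W)$ and
    \begin{equation}\label{eq:ell}
        \ell(w)^2=Q(w)+Q'(gw).
    \end{equation}
    Given $g$, there is at most one such $\ell$, and by (1) there is one exactly when $f_{Q'}\circ g=f_Q$.
    This is (2).
    Now take $Q'=Q$.
    Equation \eqref{eq:ell} shows that $\ell$ depends continuously on $g$, and that $\ell(\Lambda)\subset\cO$ if $g\Lambda=\Lambda$ and $Q(\Lambda)\subset\cO$.
    This gives (3).
    Finally, (4) follows from (2), and from (3) at all places.
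\end{proof}

\subsection{Gauss sums and orbits}\label{subsec:orbits}
Let $F$ be local, and let $dw$ be the self-dual measure on $W$.
The Weil index of $f\in X$ is the Gauss sum
\begin{equation*}
    \gamma(f)=\int_Mf(w)\,dw,
\end{equation*}
where $M$ is any sufficiently large compact open subgroup of $W$.

\begin{lemma}\label{lem:gauss}
    The number $\gamma(f)$ is well defined, invariant under $\Sp(W)$, and multiplicative in orthogonal sums.
    If $f$ is trivial on a lattice $M_0$ with $M_0^*=M_0$, then $\gamma(f)=1$.
    Moreover
    \begin{equation}\label{eq:gamma}
        \gamma(f^u)=f(u)\gamma(f),\qquad\gamma(f_0^u)=\psi(Q_0(u))\in\{\pm1\}.
    \end{equation}
\end{lemma}
\begin{proof}
    Choose a lattice $M_0$ on which $f$ is trivial.
    By \eqref{eq:second} we have $M_0\subset M_0^*$, and the integral of $f$ over $w+M_0$ vanishes unless $w\in M_0^*$.
    So the integral over any $M\supset M_0^*$ equals that over $M_0^*$.
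    This proves everything before \eqref{eq:gamma}, and gives $\gamma(f_0)=1$.
    Finally $f^u(w)=f(u)f(w+u)$, which yields \eqref{eq:gamma}.
\end{proof}

The next computation holds for local and global fields alike.
For $u\in W$ and $a\in A$, let $\tau_{u,a}\in\Sp(W_A)$ be the transvection $w\mapsto w+a\pair wu u$.

\begin{lemma}\label{lem:transvection}
    Let $f\in X_F$ and $u\in W$.
    There is $b\in F$ such that $f(xu)=\psi(bx)$ for all $x\in A$.
    Put $P(a)=ab+C(a)$ for $a\in F$.
    Then
    \begin{equation}\label{eq:P}
        f\circ\tau_{u,a}=f^{P(a)u},\qquad\psi(P(a)x)=\psi\bigl(a\,x(x+b)\bigr)\quad(x\in A).
    \end{equation}
\end{lemma}
\begin{proof}
    Since $\pair uu=0$, the map $x\mapsto f(xu)$ is a character, trivial on $F$ in the global case.
    This gives $b$.
    The second formula is the definition of $C$.
    With $x=\pair wu$ we have $f(w+axu)=f(w)\psi(abx)\psi(ax^2)$, which is the first.
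\end{proof}

\begin{proposition}\label{prop:local-orbit}
    Let $F$ be local.
    The orbits of $\Sp(W)$ on $X$ are the two nonempty open sets $X^\pm=\{f\mid\gamma(f)=\pm1\}$.
\end{proposition}
\begin{proof}
    By Lemma \ref{lem:gauss} these sets are nonempty, open and invariant.
    Suppose that $\gamma(f^u)=\gamma(f)$, so that $\psi(b)=f(u)=1$ in the notation of Lemma \ref{lem:transvection}.
    It suffices to show that $1\in P(F)$.
    The compact group $P(\cO)$ has the compact annihilator $\{x\mid x(x+b)\in\cO\}$, so it is open.
    Hence $P(F)$ is closed.
    Its annihilator is $\{0,b\}$ by \eqref{eq:P}, and therefore $P(F)=\{y\mid\psi(by)=1\}$, which contains $1$.
\end{proof}

By Proposition \ref{prop:dictionary}, this recovers the classical fact that there are two odd spaces over a local field.
We call them $V^+$ and $V^-$, according to the sign of $\gamma$.
The space $V^+=V_{Q_0}$ is the split one.

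For $m\geq0$, we say that an $\cO$-lattice $\Lambda\subset W$ has \emph{index $\fp^m$} if $\Lambda^*=\fp^{-m}\Lambda$.
This means that $\Lambda$ has coordinates $(x_i,y_i)$ in which $\pair{\ }{\ }$ is the polar form of $\varpi^m\sum x_iy_i$.
Such lattices exist and form one orbit under $\Sp(W)$.
Put $\delta_+=0$, and choose $\delta_-\in\cO$ such that $T^2+T+\delta_-$ is irreducible modulo $\fp$.
In the coordinates of $\Lambda$, define elements of $\mathcal Q$ by
\begin{equation}\label{eq:Qm}
    Q_0^+=\sum_{i=1}^nx_iy_i,\qquad Q_m^\epsilon=\varpi x_1^2+\varpi^{2m-1}\delta_\epsilon y_1^2+\varpi^m\sum_{i=1}^nx_iy_i\quad(m\geq1).
\end{equation}
Finally put $X_\Lambda=\{f\in X\mid f|_\Lambda=1\}$ and $X_\Lambda^\circ=X_\Lambda\setminus X_{\fp^{-1}\Lambda}$.
By \eqref{eq:second}, the set $X_{\fp^{-1}\Lambda}$ is empty if $m\leq1$.

\begin{proposition}\label{prop:integral-orbit}
    Let $\Lambda$ have index $\fp^m$.
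    The set $X^\circ_\Lambda\cap X^\epsilon$ is empty if $(m,\epsilon)=(0,-)$.
    Otherwise it is a single orbit of $\Sp(\Lambda)$, and it contains $\psi\circ Q_m^\epsilon$.
\end{proposition}
\begin{proof}
    The first assertion is part of Lemma \ref{lem:gauss}.
    Let $f=\psi\circ Q_m^\epsilon$.
    It is trivial on $\Lambda$, and for $m\geq1$ the term $\varpi x_1^2$ makes it nontrivial on $\fp^{-1}\Lambda$.
    To see that $\gamma(f)=\epsilon$ when $m\geq1$, we may assume $n=1$, by multiplicativity.
    Putting $y=\varpi^{m-1}y_1$, the form of the associated odd space becomes $z^2+\varpi(x_1^2+x_1y+\delta_\epsilon y^2)$.
    This is split for $\epsilon=+$ and anisotropic for $\epsilon=-$, as required.

    It remains to prove transitivity.
    The group $\Lambda^*$ acts simply transitively on $X_\Lambda$.
    Let $f\in X_\Lambda$, let $u$ be a primitive vector of $\Lambda^*$, and take $b$ and $P$ as in Lemma \ref{lem:transvection}.
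    Then $b\in\fp^{-m}$, and $\tau_{u,a}\in\Sp(\Lambda)$ for $a\in\fp^m$.
    The annihilator of the compact group $P(\fp^m)$ is $\{x\mid x(x+b)\in\fp^{-m}\}$.
    If $m\leq1$ or $\ord(b)=-m$, this set is $\cO\cup(b+\cO)$, so $P(\fp^m)=\{y\in\cO\mid f(yu)=1\}$.
    By \eqref{eq:gamma} and \eqref{eq:P} we have shown:
    \begin{quote}
        $(*)$ If $m\leq1$, or if $f$ is nontrivial on $\fp^{m-1}u$, then each $f^{yu}$ with $y\in\cO$ and $\gamma(f^{yu})=\gamma(f)$ is in the $\Sp(\Lambda)$-orbit of $f$.
    \end{quote}
    This settles the case $m\leq1$.

    Let $m\geq2$, and let $h=\psi\circ(\varpi^m\sum x_iy_i)\in X_{\fp^{-1}\Lambda}$.
    Then $X_\Lambda^\circ$ consists of the $h^u$ with $u$ primitive in $\Lambda^*$.
    Call $u_1,u_2\in\Lambda^*$ transverse if $\ord\pair{u_1}{u_2}=-m$, that is, if they are not orthogonal in the symplectic space $\Lambda^*/\fp\Lambda^*$.
    In that case $u=u_1+u_2$ is primitive and $h^{u_1}$ is nontrivial on $\fp^{m-1}u$.
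    So by $(*)$, the functions $h^{u_1}$ and $h^{u_2}$ are in one orbit if they have the same sign.
    Now let $u_1,u_2$ be any primitive vectors with $\gamma(h^{u_1})=\gamma(h^{u_2})$.
    A vector space is not the union of two proper subspaces, so some $u_3$ is transverse to both.
    The function $h^{u_3}$ is nontrivial on $\fp^{-1}\Lambda\subset\fp\Lambda^*$.
    By \eqref{eq:gamma}, adding an element of $\fp^{-1}\Lambda$ to $u_3$ gives $h^{u_3}$ either sign, and it keeps transversality.
    Hence $h^{u_1}$ and $h^{u_2}$ are in one orbit.
\end{proof}

Now let $F$ be global.
For $f\in X$, let $\boldsymbol\gamma(f)=(\gamma(f_v))_v$ be the family of the signs of its local components.
By \eqref{eq:gamma}, this defines a locally constant map $\boldsymbol\gamma\colon X\to\bigoplus_v\{\pm1\}$.
Part (2) below is a form of the Hasse principle for odd spaces; we include a direct proof.

\begin{proposition}\label{prop:global-orbit}
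    Let $F$ be global.
    \begin{enumerate}[(1)]
        \item The orbits of $\Sp(W_\A)$ on $X$ are the fibers of $\boldsymbol\gamma$. In particular they are open.
        \item The map $\boldsymbol\gamma$ induces a bijection from $X_F/\Sp(W)$ onto the set of families $(\epsilon_v)\in\bigoplus_v\{\pm1\}$ with $\prod_v\epsilon_v=1$.
    \end{enumerate}
\end{proposition}
\begin{proof}
    For (1), use Proposition \ref{prop:integral-orbit} with $m=0$ at almost all places, and Proposition \ref{prop:local-orbit} at the others.

    By \eqref{eq:gamma}, the set $\boldsymbol\gamma(X_F)$ is the subgroup $\{(\psi_v(a))_v\mid a\in F\}$.
    A character of $\bigoplus_v\{\pm1\}$ is given by an adele $e$ with all components in $\{0,1\}$.
    It kills this subgroup if and only if $\psi(eF)=1$, that is, $e\in F$, that is, $e=0$ or $1$.
    So the image is as stated.

    For injectivity, let $f\in X_F$ and $u\in W$ satisfy $\boldsymbol\gamma(f^u)=\boldsymbol\gamma(f)$.
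    In the notation of Lemma \ref{lem:transvection}, this says that $\psi_v(b)=1$ for every $v$.
    We must show that $1\in P(F)$.
    As $P(F)$ is closed in $\A$, it suffices to show that $\psi(x)=1$ for every $x$ in its annihilator.
    By \eqref{eq:P}, such an $x$ satisfies $x^2+bx=d$ for some $d\in F$.
    The polynomial $T^2+bT+d$ has a root in every $F_v$.
    Hence it has a root $x_0\in F$: by the Chebotarev theorem if $b\neq0$, and because $F_v/F$ is separable if $b=0$.
    Every component of $x-x_0$ is $0$ or $b$, so $\psi(x)=\psi(x-x_0)=1$.
\end{proof}

\section{Main theorem}\label{sec:main}
We now introduce the Jacobi group, its representations and its level structures.
The main theorems are stated in Subsection \ref{subsec:mainthm}.

\subsection{The Jacobi group}\label{subsec:group}
The Heisenberg group is $H=W_A\times A$ with the law
\begin{equation*}
    (w,t)(w',t')=(w+w',t+t'+\pair w{w'}).
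\end{equation*}
The Jacobi group is $J=J(W)=\Sp(W_A)\ltimes H$, where $g(w,t)g^{-1}=(gw,t)$.
It is the stabilizer of a nonzero vector in $\Sp_{2n+2}$.
In the global case we also write $J(\A)$ for $J$, and $J(F)$ for its subgroup of rational points.
The subgroup $Z=\{(0,t)\}$ is central.
Rescaling $t$ shows that the normalizations of Subsection \ref{subsec:second} lose no generality.

An alternating form in characteristic two is symmetric, so $H$ is commutative.
By \eqref{eq:second}, its characters which restrict to $\psi$ on $Z$ are exactly the
\begin{equation*}
    \chi_f(w,t)=f(w)\psi(t),\qquad f\in X.
\end{equation*}

Let $Y\subset W$ be an isotropic subspace of dimension $r\geq1$, and write $W=Y\oplus W'\oplus Y^\vee$ with $Y^\vee$ isotropic and $W'=(Y\oplus Y^\vee)^\perp$.
Let $N\subset\Sp(W_A)$ be the unipotent radical of the stabilizer of $Y$, and put $N^J=N\times(Y_A\times\{0\})\subset J$.
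This group is normalized by $M^J=\GL(Y_A)\times J(W')$, and the groups $M^JN^J$ play the role of the maximal parabolic subgroups of $J$.
If $W'=0$, then $J(W')=Z$, the set $X(W')$ is a single point of sign $+$, and the corresponding orthogonal group is trivial.

\subsection{Representations of the Jacobi group}\label{subsec:reps}
Let $\Rep_{R,\psi}(J)$ be the category of smooth representations of $J$ on which $Z$ acts by $\psi$.
Let $f\in X$, and let $\pi$ be a smooth representation of $G_f$.
We define $\cS_f(\pi)$ to be the space of locally constant functions $\phi\colon\Sp(W_A)\to\pi$, with support compact modulo $G_f$, such that $\phi(\sigma g)=\pi(\sigma)\phi(g)$ for $\sigma\in G_f$.
The Jacobi group acts on it by
\begin{equation}\label{eq:action}
    (g'\phi)(g)=\phi(gg'),\qquad((w,t)\phi)(g)=\psi(t)f(gw)\phi(g).
\end{equation}
Thus $\cS_f(\pi)$ is compactly induced from the representation $\pi\otimes\chi_f$ of $G_fH$.
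If $\pi$ is a unitary representation on a Hilbert space, we write $\widehat\cS_f(\pi)$ for the corresponding unitary induction.

For an odd space $V$, we choose $Q$ and an isometry $V\cong V_Q$.
Proposition \ref{prop:dictionary} then turns $\cS_{f_Q}$ and $\widehat\cS_{f_Q}$ into functors on representations of $\SO(V_A)$, which we call $\cS$ and $\widehat\cS$.
By part (2) of that proposition, another choice changes them only by an isomorphism, namely a left translation.

Let $F$ be global.
A function on an adelic group is called smooth if it is right invariant under an open subgroup.
Let $\cA_\psi(J)$ be the space of smooth functions $\Phi\colon J(F)\backslash J(\A)\to R$ on which $Z$ acts by $\psi$.
Let $\cA(\SO(V))$ be the space of smooth functions $\SO(V)\backslash\SO(V_\A)\to R$.
We call $\Phi$ cuspidal if
\begin{equation*}
    \Phi^{Y}(j)=\int_{(N^J\cap J(F))\backslash N^J}\Phi(xj)\,dx
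\end{equation*}
vanishes for all $j\in J(\A)$ and all isotropic $Y\neq0$.
For $f\in X_F$ put
\begin{equation}\label{eq:coefficient}
    \Phi_f(j)=\int_{W\backslash W_\A}\Phi((w,0)j)f(w)\,dw.
\end{equation}
The integrand is $W$-periodic by \eqref{eq:second}.
For $V=V_Q$, we call the restriction of $\Phi_{f_Q}$ to $G_{f_Q}=\SO(V_\A)$ the \emph{Shimura lift} $\operatorname{Sh}_V(\Phi)$.

\subsection{Definition of conductors}\label{subsec:conductors}
Let $F$ be local, and fix for each $m\geq0$ a lattice $\Lambda_m\subset W$ of index $\fp^m$.
For $\Pi\in\Rep_{R,\psi}(J)$, put
\begin{equation*}
    \Pi(m)=\{\xi\in\Pi\mid\text{$\xi$ is fixed by $\Sp(\Lambda_m)$ and by $(w,0)$ for all $w\in\Lambda_m$}\}.
\end{equation*}
If some $\Pi(m)$ is nonzero, the least such $m$ is the \emph{conductor} $c(\Pi)$, and the nonzero elements of $\Pi(c(\Pi))$ are the \emph{newforms} of $\Pi$.
The functor $\Pi\mapsto\Pi(m)$ is represented by a compactly induced representation.
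Its endomorphism ring is the usual Hecke algebra of index $\fp^m$.

By Proposition \ref{prop:integral-orbit}, if $(m,\epsilon)\neq(0,-)$, then $V^\epsilon$ contains a lattice $L_m^\epsilon$ with the quadratic form $Q_m^\epsilon+z^2$, where $Q_m^\epsilon$ is as in \eqref{eq:Qm}.
Let $K_m^\epsilon\subset\SO(V^\epsilon)$ be its stabilizer.
It is well defined up to conjugacy, and $K_0^+$ is hyperspecial.
We agree that $\pi^{K_0^-}=0$.

If $F$ is global and $\fm=\sum m_vv$ is an effective divisor, we define $\Pi(\fm)$ by imposing the condition of index $\fp_v^{m_v}$ at every place $v$.
At almost all places we use the lattice spanned by the fixed symplectic basis.
The elements of $\cA_\psi(J)(\fm)$ are the \emph{Jacobi forms of index $\fm$}.
For $\fm=0$ we speak of index one.

\subsection{Main theorem}\label{subsec:mainthm}
\begin{theorem}\label{thm:local}
    Let $F$ be local.
    \begin{enumerate}[(1)]
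        \item The functor $(\pi^+,\pi^-)\mapsto\cS(\pi^+)\oplus\cS(\pi^-)$ is an equivalence of categories
              \begin{equation*}
                  \Rep_R(\SO(V^+))\times\Rep_R(\SO(V^-))\longrightarrow\Rep_{R,\psi}(J).
              \end{equation*}
        \item Let $\pi$ be a representation of $\SO(V^\epsilon)$, and $U$ the unipotent radical of the stabilizer of a totally singular subspace of $V^\epsilon$ of dimension $r=\dim Y$. There is a functorial isomorphism of representations of $M^J$
              \begin{equation*}
                  \cS(\pi)_{N^J}\cong\cS(\pi_U)\otimes|\det\nolimits_Y|,
              \end{equation*}
              where $\cS$ on the right is the functor of degree $n-r$. If $r=n$ and $\epsilon=-$, there is no such subspace, and $\cS(\pi)_{N^J}=0$.
        \item The functor $\widehat\cS$ gives the equivalence (1) for unitary representations. An irreducible unitary $\pi$ embeds in $L^2(\SO(V^\epsilon))$ if and only if $\widehat\cS(\pi)$ embeds in $L^2(Z\backslash J,\psi)$.
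    \end{enumerate}
\end{theorem}
\begin{proof}
    Combine Proposition \ref{prop:local-orbit} with Propositions \ref{prop:mackey}, \ref{prop:jacquet} and \ref{prop:unitary}.
\end{proof}

The group $\GL(Y)$ acts on $N^J$ with modulus $|\det|^{2n-r+2}$ and on $U$ with modulus $|\det|^{2n-r}$.
So if $R$ contains $q^{1/2}$, part (2) says that $\cS$ commutes with normalized Jacquet functors.
Hence it commutes with their right adjoints, the normalized parabolic inductions.
In particular $\cS$ preserves cuspidality, and it sends a principal series to the principal series with the same inducing character.

\begin{theorem}\label{thm:global}
    Let $F$ be global, and let $V$ run over the isometry classes of odd spaces.
    \begin{enumerate}[(1)]
        \item Sending $\Phi$ to the family of functions $g\mapsto\operatorname{Sh}_V(g\Phi)$ is an isomorphism of representations of $J(\A)$
              \begin{equation*}
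                  \cA_\psi(J)\overset{\sim}{\longrightarrow}\bigoplus_V\cS\bigl(\cA(\SO(V))\bigr).
              \end{equation*}
        \item It maps the cuspidal subspace onto $\bigoplus_V\cS(\cA_{\mathrm{cusp}}(\SO(V)))$.
        \item For $R=\C$ and compatible Haar measures, it extends to a unitary isomorphism
              \begin{equation*}
                  L^2(J(F)Z\backslash J(\A),\psi)\cong\widehat{\bigoplus_V}\ \widehat\cS\bigl(L^2(\SO(V)\backslash\SO(V_\A))\bigr).
              \end{equation*}
              The irreducible subrepresentations of the left side are the $\widehat\cS(\pi)$ with $\pi$ in the discrete spectrum of some $\SO(V)$, and $\widehat\cS(\pi)$ has the same multiplicity as $\pi$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    See Propositions \ref{prop:fourier} and \ref{prop:cusp}.
\end{proof}

We turn to levels and newforms.

\begin{theorem}\label{thm:level}
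    Let $F$ be local.
    For $m\geq0$ and $\pi\in\Rep_R(\SO(V^\epsilon))$ there is a functorial isomorphism
    \begin{equation*}
        \cS(\pi)(m)\cong\bigoplus_{0\leq j\leq m,\ j\equiv m\ (2)}\pi^{K_j^\epsilon}.
    \end{equation*}
    In particular, the Hecke algebra of index $\fp^0$ is isomorphic to the spherical Hecke algebra of $\SO(V^+)$.
\end{theorem}
\begin{proof}
    The first assertion is Proposition \ref{prop:level}.
    For the second, take endomorphisms of the two functors for $m=0$ and use Theorem \ref{thm:local} (1).
\end{proof}

\begin{corollary}\label{cor:index}
    Let $F$ be global and $\fm$ an effective divisor.
    Then
    \begin{equation*}
        \cA_\psi(J)(\fm)\cong\bigoplus_{(j_v)}\bigoplus_V\cA(\SO(V))^{\prod_vK_{j_v}^{\epsilon_v}}.
    \end{equation*}
    Here $0\leq j_v\leq m_v$, $j_v\equiv m_v\ (2)$, $V_v\cong V^{\epsilon_v}$, and $V$ is split wherever $j_v=0$.
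    The isomorphism preserves cusp forms and commutes with the spherical Hecke algebras at the places outside $\fm$.
    In particular, over any $R$, the Jacobi forms of index one are isomorphic as a Hecke module to the everywhere unramified functions in $\cA(\SO(V))$, with $V$ split.
\end{corollary}
\begin{proof}
    Apply Theorem \ref{thm:global} and the proof of Proposition \ref{prop:level}, noting that the orbits of $\prod_v\Sp(\Lambda_v)$ on $\prod_vX_{\Lambda_v}$ are the products of the local orbits.
    For any place $v$, the adelic functor $\cS$ is the composite of the functors at $v$ and away from $v$.
    So the equivariance at $v$ follows from the functoriality in Theorem \ref{thm:level}.
\end{proof}

Let now $n=1$ and $R=\C$.
Every odd space is then the space $B^0$ of elements of trace zero in a quaternion algebra $B$, with the reduced norm, and $\SO(B^0)=B^\times/F^\times$ \cite[\S15]{kmrt}.
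Let $F$ be local, and let $\pi$ be an irreducible representation of $\SO(V^\epsilon)$, infinite-dimensional if $\epsilon=+$.
Let $\pi'$ be $\pi$ itself if $\epsilon=+$, and its Jacquet--Langlands transfer to $\PGL_2(F)$ if $\epsilon=-$.
The conductor $c(\pi)$ and the root number $\varepsilon(\pi)\in\{\pm1\}$ are defined by
\begin{equation*}
    \varepsilon(s,\pi',\psi)=\varepsilon(\pi)q^{-c(\pi)(s-\frac12)}.
\end{equation*}

\begin{theorem}\label{thm:newform}
    Let $\pi$ be as above and $\Pi=\cS(\pi)$.
    \begin{enumerate}[(1)]
        \item If $\varepsilon(\pi)\neq\epsilon$, then $\Pi(m)=0$ for all $m$.
        \item If $\varepsilon(\pi)=\epsilon$, then $c(\Pi)=c(\pi)$, and
              \begin{equation*}
                  \dim_\C\Pi(m)=1+\left\lfloor\frac{m-c(\pi)}2\right\rfloor\qquad(m\geq c(\pi)).
              \end{equation*}
              In particular the newform of $\Pi$ is unique up to a scalar.
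    \end{enumerate}
\end{theorem}
\begin{proof}
    This follows from Theorem \ref{thm:level} and Propositions \ref{prop:conductor} and \ref{prop:existence}.
\end{proof}

For $F$ global and $n=1$, let $\cA^0_\psi(J)$ be the part of the cuspidal space which corresponds under Theorem \ref{thm:global} to infinite-dimensional representations.
Thus we discard only the characters of the anisotropic groups $\SO(V)$.

\begin{corollary}\label{cor:SZ}
    The space $\cA^0_\psi(J)(\fm)$ is a direct sum of Hecke eigenspaces, one for each cuspidal representation $\tau$ of $\PGL_2(\A)$ with $\varepsilon(\frac12,\tau)=1$ and $c(\tau_v)\leq m_v$ for all $v$.
    The eigenspace attached to $\tau$ has the Hecke eigenvalues of $\tau$, and its dimension is
    \begin{equation*}
        \prod_v\left(1+\left\lfloor\frac{m_v-c(\tau_v)}2\right\rfloor\right).
    \end{equation*}
    In particular, each such $\tau$ of conductor exactly $\fm$ occurs with multiplicity one.
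\end{corollary}
\begin{proof}
    We use multiplicity one and the global Jacquet--Langlands correspondence, which hold in every characteristic \cite{jl,br}.
    They say that the infinite-dimensional cuspidal representations of $B^\times_\A/\A^\times$ occur once each, and correspond bijectively to the $\tau$ which are square-integrable wherever $B$ ramifies.
    The functor $\cS$ commutes with restricted tensor products.
    So by Theorem \ref{thm:newform}, a pair $(\tau,B)$ can contribute only if $B$ ramifies exactly where $\varepsilon(\tau_v)=-1$.
    Such a $B$ exists if and only if $\varepsilon(\frac12,\tau)=1$.
    In that case $\tau$ does transfer to $B$, since a principal series induced from $\mu\otimes\mu^{-1}$ has root number $\mu(-1)=1$.
    The dimension is given by Theorem \ref{thm:newform}.
\end{proof}

\subsection{Relation with the classical theory}\label{subsec:classical}
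This subsection is not used in the proofs.
The definition of $J$ makes sense over any field.
In characteristic zero, tensoring with the Schr\"odinger--Weil representation identifies the genuine representations of $\Mp_{2n}$ with the representations of $J$ with central character $\psi$ \cite{bs,ish2}.
So Theorem \ref{thm:local} is the counterpart of the results of \cite{gs1,gs2,tw,hw}, and Theorem \ref{thm:global} is that of \cite{wal,gi,li}.

Over $\mathbb Q$, Jacobi forms of index one make up Kohnen's plus space \cite{ez}.
Thus the last assertion of Corollary \ref{cor:index} is, for $n=1$, the analogue of Kohnen's isomorphism \cite{koh}.
For $n=2$ it is the analogue of the isomorphisms conjectured by Ibukiyama and proved by Ishimoto \cite{ish2}.

Our level structure is the index of a Jacobi form, and not the group $\Gamma_0(\fp^m)$ of \cite{rs,ish}.
Accordingly, the condition on the root number and the multiplicities in Corollary \ref{cor:SZ} have the same shape as in the theorem of Skoruppa--Zagier \cite{sz}.

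\section{The local correspondence}\label{sec:local}
In this section we prove Theorems \ref{thm:local} and \ref{thm:level}.
Several statements are also needed for adelic groups, so $F$ may be local or global unless we say otherwise.

\subsection{Equivalence of categories}
All orbits of $\Sp(W_A)$ on $X$ are open, by Propositions \ref{prop:local-orbit} and \ref{prop:global-orbit}.
Hence they are closed, and a compact set meets finitely many of them.
As $\Sp(W_A)$ is $\sigma$-compact, each orbit is homeomorphic to the corresponding quotient $G_f\backslash\Sp(W_A)$.
Let $(f_i)$ be a system of representatives of the orbits.

Let $\Pi\in\Rep_{R,\psi}(J)$ and $f\in X$.
By \eqref{eq:second}, the map $w\mapsto f(w)\Pi(w,0)$ is a smooth representation of $W_A$.
For a closed subgroup $W_1\subset W_A$, let $\Pi_{W_1,f}$ be its module of $W_1$-coinvariants.
Put $\Pi_f=\Pi_{W_A,f}$; this is a smooth representation of $G_f$.
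For a compact subgroup $M\subset W_A$, we have the idempotent
\begin{equation*}
    e_{M,f}=\vol(M)^{-1}\int_Mf(w)\Pi(w,0)\,dw.
\end{equation*}
A vector maps to zero in $\Pi_{W_1,f}$ if and only if it is killed by $e_{M,f}$ for some compact open $M\subset W_1$.

\begin{lemma}\label{lem:restriction}
    Let $f,h\in X$.
    The kernel of $\cS_h(\pi)\to\cS_h(\pi)_{W_1,f}$ consists of the functions which vanish on $\{g\mid h\circ g=f\text{ on }W_1\}$.
\end{lemma}
\begin{proof}
    By \eqref{eq:action}, the operator $e_{M,f}$ is multiplication by the characteristic function of $\{g\mid h\circ g=f\text{ on }M\}$.
    As $M$ exhausts $W_1$, these closed sets decrease to the set in the statement.
    Now use that supports are compact modulo $G_h$.
\end{proof}

\begin{proposition}\label{prop:mackey}
    The functors $(\pi_i)\mapsto\bigoplus_i\cS_{f_i}(\pi_i)$ and $\Pi\mapsto(\Pi_{f_i})$ are mutually quasi-inverse equivalences between $\prod_i\Rep_R(G_{f_i})$ and $\Rep_{R,\psi}(J)$.
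\end{proposition}
\begin{proof}
    We follow the method of \cite{bz}.
    Evaluation at $1$ maps $\cS_{f_i}(\pi)$ onto $\pi$: a vector $\xi$ is the value of a function supported on $G_{f_i}K$, where $K$ is compact open and $K\cap G_{f_i}$ fixes $\xi$.
    So by Lemma \ref{lem:restriction}, the module $\cS_{f_i}(\pi)_{f_k}$ is $\pi$ if $k=i$ and zero otherwise.

    Conversely, let $\Pi\in\Rep_{R,\psi}(J)$.
    For $\xi\in\Pi$, let $\phi_{\xi,i}(g)$ be the image of $\Pi(g)\xi$ in $\Pi_{f_i}$.
    If $\xi$ is fixed by $(w,0)$ for all $w$ in a compact open $M$, then $\phi_{\xi,i}(g)\neq0$ implies that $f_i\circ g$ is trivial on $M$.
    The elements of $X$ that are trivial on $M$ form a compact set, being either none or an orbit of $M^*$.
    Hence $\xi\mapsto(\phi_{\xi,i})$ is a map
    \begin{equation*}
        \Pi\longrightarrow\bigoplus_i\cS_{f_i}(\Pi_{f_i}),
    \end{equation*}
    and it is $J$-equivariant by \eqref{eq:action}.
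    By the first paragraph it becomes bijective after applying $(\ )_{f_i}$, and so, by equivariance, after applying $(\ )_f$ for any $f\in X$.
    These functors are exact.
    It therefore remains to show that a nonzero $\Pi$ has some $\Pi_f\neq0$, and to apply this to the kernel and the cokernel.

    Let $\xi\neq0$.
    Choose compact open subgroups $M_1\subset M_2\subset\cdots$ exhausting $W_A$, with $M_1$ so small that $e_{M_1,h_1}\xi=\xi$ for some $h_1\in X$.
    The group $M_{k+1}/M_k$ is an elementary abelian $2$-group.
    So $e_{M_k,h}$ is the sum of the distinct $e_{M_{k+1},h'}$ with $h'=h$ on $M_k$.
    We may thus choose inductively $h_{k+1}\in X$, equal to $h_k$ on $M_k$, with $e_{M_{k+1},h_{k+1}}\xi\neq0$.
    The $h_k$ converge to some $f\in X$, and $\xi$ has nonzero image in $\Pi_f$.
\end{proof}

\begin{proposition}\label{prop:unitary}
    The functor $(\pi_i)\mapsto\widehat\bigoplus_i\widehat\cS_{f_i}(\pi_i)$ is an equivalence from families of unitary representations of the $G_{f_i}$ to unitary representations of $J$ on which $Z$ acts by $\psi$.
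    The representation $L^2(Z\backslash J,\psi)$ corresponds to a nonzero multiple of $L^2(G_{f_i})$ for each $i$.
\end{proposition}
\begin{proof}
    We use Mackey's theorem \cite[Chapter 6]{fol}.
    For a character $\chi$ of the abelian normal subgroup $H$ whose orbit is locally closed, it says that induction is an equivalence from the unitary representations of the stabilizer of $\chi$ on which $H$ acts by $\chi$, to the unitary representations of $J$ whose spectral measure on $\widehat H$ is carried by that orbit.
    The subgroup $Z$ acts by $\psi$ exactly when the spectral measure is carried by $X$, and $X$ is a countable union of open and closed orbits.
    This gives the first assertion.

    By induction in stages, $L^2(Z\backslash J,\psi)$ is the direct integral over $f\in X$ of the representations $\operatorname{Ind}_H^J\chi_f\cong\widehat\cS_f(L^2(G_f))$.
    These depend only on the orbit of $f$, and each orbit has positive measure.
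\end{proof}

\subsection{Jacquet modules}
We keep the notation $Y$, $W'$, $N$ of Subsection \ref{subsec:group}.

\begin{lemma}\label{lem:unipotent}
    Let $f\in X_F$ be trivial on $Y_A$.
    \begin{enumerate}[(1)]
        \item We have $f=f_Q$ for some $Q$ with $Q|_Y=0$. The group $U=N\cap G_f$ is the unipotent radical of the stabilizer of $Y\subset V_Q$ in $\SO(V_{Q,A})$.
        \item There is a continuous homomorphism $s$ from $Y_A$ to the center of $N$ such that $f\circ s(y)=f^y$. We have $N=U\times s(Y_A)$, and the same decomposition holds for rational points.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Write $f=f_Q$.
    The form $Q|_Y$ is additive and is killed by $\psi$.
    As in the proof of Proposition \ref{prop:dictionary} (1), it is the square of a linear form $\ell$.
    Extend $\ell$ to $W$, and replace $Q$ by $Q+\ell^2$.
    Now $Y$ is the set of singular vectors in $Y\oplus F\subset V_Q$.
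    So an isometry of $V_Q$ whose image lies in $N$ fixes $Y$ pointwise.
    It induces on $(Y^\perp\oplus F)/Y$ an isometry that is trivial modulo the radical, hence trivial by \eqref{eq:ell}.
    Thus it lies in the unipotent radical.
    The converse is clear, and the adelic case follows place by place.

    For (2), choose a basis $(y_i)$ of $Y$ and $a\in F$ with $C(a)=1$.
    Put $s(\sum x_iy_i)=\prod_i\tau_{y_i,ax_i^2}$ for $x_i\in A$.
    These transvections are central in $N$, and $s$ is a homomorphism preserving rationality.
    By \eqref{eq:second},
    \begin{equation*}
        f(\tau_{y_i,ax^2}w)=f(w)\psi(ax^2\pair w{y_i}^2)=f(w)\psi(x\pair w{y_i}).
    \end{equation*}
    Since $N$ fixes $Y_A$, this gives $f\circ s(y)=f^y$.
    For any $x\in N$, the function $f\circ x$ agrees with $f$ on $Y^\perp_A$.
    So it equals $f^y$ for a unique $y\in Y_A$, which is rational if $x$ is.
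    Then $x\in Us(y)$.
\end{proof}

\begin{proposition}\label{prop:jacquet}
    Theorem \ref{thm:local} (2) holds.
\end{proposition}
\begin{proof}
    Put $\Pi=\cS(\pi)$.
    By Proposition \ref{prop:mackey} for $W'$, which is trivial if $W'=0$, it suffices to compute $(\Pi_{N^J})_{f'}$ as a representation of $\GL(Y)\times G_{f'}$, for $f'=f_{Q'}\in X(W')$.
    Put
    \begin{equation*}
        Q(y+w'+y^\vee)=\pair y{y^\vee}+Q'(w'),\qquad f=f_Q.
    \end{equation*}
    Then $\gamma(f)=\gamma(f')$, the group $\GL(Y)\times G_{f'}$ is a Levi subgroup of $G_f=\SO(V_Q)$, and
    \begin{equation*}
        (\Pi_{N^J})_{f'}=(\Pi_{Y^\perp,f})_N.
    \end{equation*}
    The elements of $X$ which agree with $f$ on $Y^\perp$ are the $f^y=f\circ s(y)$ with $y\in Y$.
    If $\gamma(f')\neq\epsilon$, then $\Pi_{Y^\perp,f}=0$ by Lemma \ref{lem:restriction}.
    If $\gamma(f')=\epsilon$, we may realize $\Pi$ as $\cS_f(\pi)$.
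    The same lemma shows that $\phi\mapsto\phi\circ s$ identifies $\Pi_{Y^\perp,f}$ with $C_c^\infty(Y,\pi)$.
    Here $U$ acts through $\pi$, and $s(Y)$ acts by translation.
    Hence the map
    \begin{equation*}
        \phi\longmapsto\int_Y[\phi(s(y))]\,dy\in\pi_U
    \end{equation*}
    identifies the $N$-coinvariants with $\pi_U$.
    For $\sigma\in\GL(Y)\times G_{f'}$ we have $f^y\circ\sigma=f^{\sigma^{-1}y}$, and so $s(y)\sigma\in\sigma Us(\sigma^{-1}y)$.
    A change of variables in the integral shows that $\sigma$ acts by $|\det_Y\sigma|\,\pi_U(\sigma)$.
\end{proof}

\subsection{Vectors of given index}
\begin{proposition}\label{prop:level}
    The isomorphism of Theorem \ref{thm:level} holds.
\end{proposition}
\begin{proof}
    Put $\Lambda=\Lambda_m$, and realize $\cS(\pi)$ as $\cS_f(\pi)$ with $f\in X^\epsilon$.
    By \eqref{eq:action}, a function $\phi$ is fixed by all $(w,0)$ with $w\in\Lambda$ if and only if it is supported on $\{g\mid f\circ g\in X_\Lambda\}$.
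    So evaluation gives
    \begin{equation*}
        \cS_f(\pi)(m)\cong\bigoplus_g\pi^{G_f\cap g\Sp(\Lambda)g^{-1}},
    \end{equation*}
    where $f\circ g$ runs over representatives of the $\Sp(\Lambda)$-orbits on $X_\Lambda\cap X^\epsilon$.
    The lattice $\fp^{-i}\Lambda$ has index $\fp^{m-2i}$ and has the same stabilizer as $\Lambda$, and
    \begin{equation*}
        X_\Lambda=\bigsqcup_{0\leq i\leq m/2}X^\circ_{\fp^{-i}\Lambda}.
    \end{equation*}
    By Proposition \ref{prop:integral-orbit}, there is thus one orbit for each $j=m-2i$ with $(j,\epsilon)\neq(0,-)$.
    It is represented by $f\circ g=\psi\circ Q_j^\epsilon$, written in the coordinates of $\fp^{-i}\Lambda$.
    By Proposition \ref{prop:dictionary} (2) and (3), the group $G_f\cap g\Sp(\Lambda)g^{-1}$ is then the stabilizer of a lattice isometric to $L_j^\epsilon$.
\end{proof}

\section{The global correspondence}\label{sec:global}
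In this section $F$ is global.
By Proposition \ref{prop:dictionary}, the isometry classes of odd spaces are the $\Sp(W)$-orbits on $X_F$.
We choose a representative $f_V\in X_F$ for each $V$.
By Proposition \ref{prop:global-orbit}, distinct $f_V$ lie in distinct orbits of $\Sp(W_\A)$.

\begin{proposition}\label{prop:fourier}
    Theorem \ref{thm:global} (1) and (3) hold.
\end{proposition}
\begin{proof}
    Let $\Phi\in\cA_\psi(J)$.
    From \eqref{eq:coefficient} we obtain
    \begin{equation}\label{eq:rules}
        \Phi_f(hj)=\chi_f(h)\Phi_f(j)\quad(h\in H),\qquad\Phi_f(\delta j)=\Phi_{f\circ\delta}(j)\quad(\delta\in\Sp(W)).
    \end{equation}
    Fourier inversion on the profinite group $W\backslash W_\A$, which has exponent $2$, gives $\Phi=\sum_{f\in X_F}\Phi_f$.
    Suppose that $\Phi$ is right invariant under $(w,0)$ for $w$ in a compact open subgroup $M$.
    By \eqref{eq:rules},
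    \begin{equation}\label{eq:support}
        \Phi_f(g)\neq0\quad\Longrightarrow\quad f\circ g\text{ is trivial on }M\qquad(g\in\Sp(W_\A)).
    \end{equation}
    This confines $f\circ g$ to a compact subset of $X$.

    By evaluating its values at $1$, we identify $\cS(\cA(\SO(V)))$ with the space of smooth functions $\phi$ on $\SO(V)\backslash\Sp(W_\A)$ whose support is compact modulo $\SO(V_\A)$.
    The map of the theorem then sends $\Phi$ to the family of the restrictions of the $\Phi_{f_V}$ to $\Sp(W_\A)$.
    By \eqref{eq:rules} and \eqref{eq:support}, it takes values in the direct sum, and it is equivariant and injective.
    Given $\phi$ as above, put
    \begin{equation*}
        \Phi((w,t)g)=\psi(t)\sum_{\delta\in\SO(V)\backslash\Sp(W)}f_V(\delta w)\,\phi(\delta g).
    \end{equation*}
    The sum is finite, because $X_F$ is discrete and closed in $X$ and the support of $\phi$ has compact image in $X$.
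    The same compactness shows that $\Phi$ is smooth.
    It is left invariant under $J(F)$.
    Its coefficient at $f_V$ is $\phi$, and its coefficients at the other $f_{V'}$ vanish.
    This proves (1).

    For $R=\C$, Parseval's identity and unfolding give
    \begin{equation*}
        \int_{J(F)Z\backslash J(\A)}|\Phi|^2=\int_{\Sp(W)\backslash\Sp(W_\A)}\sum_{f\in X_F}|\Phi_f(g)|^2dg=\sum_V\int_{\SO(V)\backslash\Sp(W_\A)}|\Phi_{f_V}(g)|^2dg.
    \end{equation*}
    The last integral is the square of the norm of the induced representation.
    Smooth square-integrable functions are dense on both sides, so we obtain the unitary isomorphism.
    The assertion on multiplicities follows from Proposition \ref{prop:unitary}.
\end{proof}

\begin{proposition}\label{prop:cusp}
    Theorem \ref{thm:global} (2) holds.
\end{proposition}
\begin{proof}
    Fix an isotropic $Y\neq0$.
    Integration over $Y\backslash Y_\A$ retains in $\Phi=\sum\Phi_f$ the terms with $f$ trivial on $Y_\A$.
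    For such an $f$, take $U$ and $s$ as in Lemma \ref{lem:unipotent}, and let $\Phi_f^U(j)$ be the integral of $\Phi_f(xj)$ over $x\in(U\cap\Sp(W))\backslash U$.
    The orbit of $f$ under $N\cap\Sp(W)$ is $\{f^y\mid y\in Y\}$.
    It consists of all elements of $X_F$ which agree with $f$ on $Y_\A^\perp$.
    Unfolding each orbit and using \eqref{eq:rules}, we find for $w\in W_\A$ and $g\in\Sp(W_\A)$ that
    \begin{equation*}
        \Phi^Y((w,0)g)=\sum_ff(w)\int_{Y_\A}\psi(\pair yw)\,\Phi_f^U(s(y)g)\,dy,
    \end{equation*}
    where $f$ runs over representatives of the orbits.
    By \eqref{eq:support}, for fixed $g$ the sum is finite and each integrand has compact support.
    The terms transform under $Y_\A^\perp\times\A\subset H$ by distinct characters.
    Each of them is, up to the factor $f(w)$, a Fourier transform on $Y_\A$.
    Therefore $\Phi^Y=0$ if and only if $\Phi_f^U=0$ for every $f\in X_F$ that is trivial on $Y_\A$.

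    Every totally singular subspace of $V_Q$ maps isomorphically onto an isotropic subspace $Y\subset W$, and $f_Q$ is trivial on $Y_\A$.
    So as $Y$ and $f$ vary, the groups $U$ are the unipotent radicals of all the maximal parabolic subgroups of all the groups $\SO(V_Q)$.
    Hence $\Phi$ is cuspidal if and only if every $\operatorname{Sh}_V(g\Phi)$ is cuspidal.
\end{proof}

\section{Newforms of degree one}\label{sec:newform}
In this section $F$ is local, $n=1$ and $R=\C$.
We fix $\epsilon$ and $\pi$ as in Theorem \ref{thm:newform}, and write $K_m=K_m^\epsilon$.
It remains to show that $\pi^{K_m}$ is a line if $m\geq c(\pi)$ and $\varepsilon(\pi)=\epsilon$, and is zero otherwise.
This is an inseparable analogue of the theorem of Tunnell and Saito \cite{tun,sai}, and of its refinement by Gross \cite{gro} in terms of orders.

\subsection{Quaternion orders}
Let $B$ be the quaternion algebra with generators $\lambda,\rho$ and relations
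\begin{equation*}
    \lambda^2=\varpi,\qquad\rho^2+\rho=\delta_\epsilon,\qquad\lambda\rho=(\rho+1)\lambda.
\end{equation*}
We write $\tr$, $\nr$ and $x\mapsto\bar x$ for its reduced trace, reduced norm and main involution.
The subfield $E=F(\lambda)$ is isomorphic to $F^{1/2}$.
Hence $\tr(E)=0$ and $\nr(E^\times)=F^\times$.
We have $B^0=E\oplus F\lambda\rho$ and
\begin{equation*}
    \nr(z+x\lambda+y\lambda\rho)=z^2+\varpi(x^2+xy+\delta_\epsilon y^2).
\end{equation*}
So we may take $V^\epsilon=B^0$, with $G=B^\times/F^\times$ acting by conjugation, and $L_m^\epsilon=L_m=\cO_E\oplus\fp^{m-1}\lambda\rho$ for $m\geq1$.
Put
\begin{equation*}
    T=E^\times/F^\times,\qquad\fA_m=\cO_E\oplus\lambda^{m-1}\cO_E\rho\quad(m\geq1).
\end{equation*}
The group $T$ is compact.
The order $\fA_1$ is the maximal order if $\epsilon=-$, and an Iwahori order if $\epsilon=+$.
Each $\fA_m=\cO_E+\lambda^{m-1}\fA_1$ is an order normalized by $E^\times$.

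\begin{lemma}\label{lem:Km}
    For $m\geq1$ we have $K_m=E^\times\fA_m^\times/F^\times$.
    Hence $\pi^T$ is the increasing union of the $\pi^{K_m}$, $m\geq1$.
    Moreover $\dim_\C\pi^T\leq1$.
\end{lemma}
\begin{proof}
    The compact group $K_1$ contains $E^\times\fA_1^\times/F^\times$, since $L_1=\fA_1\cap B^0$.
    The latter group is maximal compact, so they are equal.
    For $m\geq2$, the formula for the norm shows that $L_{m-1}=\{x\in\fp^{-1}L_m\mid\nr(x)\in\cO\}$.
    Hence $K_m\subset K_1$.
    Next,
    \begin{equation*}
        L_m=\cO_E+\fp^{m-1}L_1=\{x\in L_1\mid\tr(x\lambda)\in\fp^m\}.
    \end{equation*}
    So $E^\times$ preserves $L_m$, and $g\in\fA_1^\times$ does so if and only if $\tr(g\lambda\bar g\lambda)\in\fp^m$.
    Write $g=\alpha+\beta\rho$ with $\alpha,\beta\in\cO_E$.
    Since $g\lambda$ and $\lambda g$ have equal norms,
    \begin{equation*}
        \tr(g\lambda\bar g\lambda)=\nr(g\lambda+\lambda g)=\nr(\beta\lambda)=\varpi\beta^2.
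    \end{equation*}
    This lies in $\fp^m$ exactly when $\beta\in\lambda^{m-1}\cO_E$, which proves the first assertion.
    The groups $K_m$ therefore decrease to $T$, which proves the second.

    Let $x\in B^\times$.
    The linear form $e\mapsto\tr(ex)$ on the plane $E$ has a nonzero kernel.
    So the coset $Tx$ contains an element of trace zero, and such an element is its own inverse in $G$.
    Thus inversion preserves every double coset of $K_m$.
    By Gelfand's criterion the Hecke algebra of $K_m$ is commutative, and $\dim_\C\pi^{K_m}\leq1$.
\end{proof}

\subsection{The conductor}
The pairing $\tr(\bar xy)$ is the polar form of $\nr$, so it makes $B$ a symplectic space.
For $\Psi\in C_c^\infty(B)$ and a matrix coefficient $\varphi$ of $\pi$, put
\begin{equation*}
    \cF\Psi(x)=\int_B\Psi(y)\psi(\tr(\bar xy))\,dy,\qquad Z(s,\Psi,\varphi)=\int_{B^\times}\Psi(x)\varphi(x)|\nr x|^{s+\frac12}\,d^\times x,
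\end{equation*}
where $dy$ is self-dual and $d^\times x=|\nr x|^{-2}dx$.
The zeta integral converges for $\operatorname{Re}(s)$ large, is a rational function of $q^{-s}$, and satisfies
\begin{equation}\label{eq:GJ}
    Z(1-s,\cF\Psi,\varphi)=\epsilon\cdot\varepsilon(\pi)q^{-c(\pi)(s-\frac12)}\frac{L(1-s,\pi')}{L(s,\pi')}\,Z(s,\Psi,\varphi).
\end{equation}
This is the functional equation of Godement--Jacquet, valid in every characteristic; see \cite{gj} and \cite[\S\S24, 55, 56]{bh}.
We have rewritten it using $\varphi(x^{-1})=\varphi(\bar x)$.
The factor $\epsilon$ is the sign by which the constants for $B^\times$ and $\GL_2(F)$ differ.

\begin{proposition}\label{prop:conductor}
    Suppose that $\pi^{K_m}\neq0$ for some $m\geq0$.
    Then $\varepsilon(\pi)=\epsilon$, and $\pi^{K_m}$ is a line for $m\geq c(\pi)$ and zero for $m<c(\pi)$.
\end{proposition}
\begin{proof}
    If $\epsilon=+$, then $K_0$ is conjugate to $\PGL_2(\cO)$.
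    So $\pi^{K_0}$ is a line if $c(\pi)=0$ and is zero otherwise.
    Moreover $T$ then acts simply transitively on $\mathbb P^1(F)$, so every principal series has a nonzero $T$-fixed vector.
    Thus in all cases there is a least $m\geq1$ with $\pi^{K_m}\neq0$.
    By Lemma \ref{lem:Km}, it suffices to prove that $m=\max(1,c(\pi))$ and $\varepsilon(\pi)=\epsilon$.

    Suppose that $m=1$.
    If $\epsilon=-$, then $K_1=G$, so $\pi$ is trivial and $\pi'$ is the Steinberg representation $\mathit{St}$.
    It has conductor $1$ and root number $-1$.
    If $\epsilon=+$, then $\pi$ is an unramified principal series, with conductor $0$ and root number $1$, or it is $\chi\cdot\mathit{St}$ with $\chi$ unramified.
    In the last case the conductor is $1$, and both the root number and the eigenvalue of $\lambda$ on the Iwahori-fixed line are $-\chi(\varpi)$.
    That eigenvalue is $1$ by assumption.

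    Suppose that $m\geq2$.
    Take $\varphi(x)=\langle\pi(x)\xi,\xi^\vee\rangle$ with $\xi\in\pi^{K_m}$ and $\varphi(1)=1$, and let $\Psi$ be the characteristic function of $\fA_m$.
    We have $\fA_m=\fA_m^\times\sqcup\lambda\fA_{m-1}$.
    The average of $\xi$ over $\fA_{m-1}^\times$ is fixed by $\lambda$, so it lies in $\pi^{K_{m-1}}=0$.
    Hence $\lambda\fA_{m-1}$ does not contribute, and $Z(s,\Psi,\varphi)=\vol(\fA_m^\times)$.

    The dual lattice of $\fA_m$ is $\lambda^{-m}\fA_m=\lambda^{-m}\cO_E\oplus\lambda^{-1}\cO_E\rho$.
    Indeed, this is an $\fA_m$-module whose elements have integral trace, so it lies in the dual.
    Equality holds because the dual of $\fA_1$ is $\lambda^{-1}\fA_1$ and
    \begin{equation*}
        [\lambda^{-m}\fA_m:\lambda^{-1}\fA_1]=q^{m-1}=[\fA_1:\fA_m].
    \end{equation*}
    Therefore $\cF\Psi(x)=q^{-m}\Psi(x\lambda^m)$.
    Since $\varphi(x\lambda)=\varphi(x)$, we obtain $Z(1-s,\cF\Psi,\varphi)=q^{-m(s-\frac12)}\vol(\fA_m^\times)$.
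    Now \eqref{eq:GJ} reads
    \begin{equation*}
        q^{-m(s-\frac12)}=\epsilon\cdot\varepsilon(\pi)q^{-c(\pi)(s-\frac12)}\frac{L(1-s,\pi')}{L(s,\pi')}.
    \end{equation*}
    If $L(s,\pi')\neq1$, then its inverse is $1\pm q^{-s-\frac12}$ or $(1-aq^{-s})(1-a^{-1}q^{-s})$.
    In neither case is $L(1-s,\pi')/L(s,\pi')$ a monomial in $q^{-s}$.
    So $L(s,\pi')=1$, and we conclude that $m=c(\pi)$ and $\varepsilon(\pi)=\epsilon$.
\end{proof}

\subsection{Existence of newforms}
The last step uses the dual pair $\operatorname O(1,1)\times\Sp_4$ acting on $C_c^\infty(B)$.
The argument is an elementary case of the idea behind Rallis's theorem on invariant distributions \cite{ral}.

\begin{proposition}\label{prop:existence}
    If $\varepsilon(\pi)=\epsilon$, then $\pi^T\neq0$.
\end{proposition}
\begin{proof}
    Suppose first that $\epsilon=+$ and that $\pi$ is not supercuspidal.
    We have seen that every principal series, irreducible or not, has a nonzero $T$-fixed vector.
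    If $\pi=\chi\cdot\mathit{St}$, then $\chi\neq1$, because $\varepsilon(\mathit{St})=-1$.
    As $\nr(E^\times)=F^\times$, the other constituent $\chi\circ\nr$ of the principal series has no $T$-fixed vector.
    So $\pi^T\neq0$.

    In the remaining cases $\pi$ is unitary, and its matrix coefficients are compactly supported on $G$.
    Assume that $\pi^T=0$.
    Let $\varphi(x)=(\pi(x)\xi,\xi)$ with $\xi\neq0$.
    Define $\Psi_0\in C_c^\infty(B)$ by
    \begin{equation*}
        \Psi_0(x)=\overline{\varphi(x)}\,|\nr x|^{-1}\quad\text{if }\ord(\nr x)\in\{0,1\},\qquad\Psi_0(x)=0\quad\text{otherwise.}
    \end{equation*}
    Let $t\in F^\times$ act unitarily on $L^2(B)$ by $(t\Psi)(x)=|t|^2\Psi(tx)$, and give $\cO^\times$ volume $1$.
    Then
    \begin{equation}\label{eq:average}
        \int_{F^\times}(t\Psi_0)(x)\,d^\times t=\overline{\varphi(x)}\,|\nr x|^{-1}\qquad(x\in B^\times).
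    \end{equation}

    \emph{Step 1. The integral of $\Psi_0$ over every Lagrangian plane $L\subset B$ is zero.}
    This is clear if $L$ contains no unit.
    Otherwise $L=xE'$, where $x\in B^\times$ and $E'$ is a Lagrangian plane containing $1$.
    Then $E'\subset B^0$, so $E'=F+Fy$ with $y^2\in F$ is a subalgebra.
    By \eqref{eq:average}, the integral is a multiple of
    \begin{equation*}
        \int_{E'^\times/F^\times}\overline{\varphi(xe)}\,de.
    \end{equation*}
    If $y^2\notin F^2$, then $E'\cong F^{1/2}$ is conjugate to $E$ by the Skolem--Noether theorem, and the integral vanishes because $\pi^T=0$.
    If $y^2\in F^2$, then $B$ is split and $E'^\times/F^\times$ is the unipotent radical of a Borel subgroup.
    The integral then vanishes because $\pi$ is supercuspidal.

    \emph{Step 2. A positive quantity.}
    The integral $Z(\frac12,\Psi,\varphi)$ converges absolutely for every $\Psi$.
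    By \eqref{eq:average} it equals $\int_{F^\times}(t\Psi,\Psi_0)\,d^\times t$, where $(\ ,\ )$ is the inner product of $L^2(B)$.
    It is visibly positive for $\Psi=\Psi_0$.
    Since $\pi'$ is square-integrable, $L(s,\pi')$ has no pole at $s=\frac12$.
    So \eqref{eq:GJ} and the hypothesis give $Z(\frac12,\cF\Psi_0,\varphi)=Z(\frac12,\Psi_0,\varphi)$, and hence
    \begin{equation}\label{eq:positive}
        \int_{F^\times}\bigl(t(\Psi_0+\cF\Psi_0),\Psi_0\bigr)\,d^\times t>0.
    \end{equation}

    \emph{Step 3. The same quantity is zero.}
    Put $D=F\oplus F$, with the dot product.
    Choose symplectic coordinates $B=D\oplus D$, and consider the partial Fourier transform
    \begin{equation*}
        \widetilde\Psi(x,y)=\int_D\Psi(x,x')\psi(x'\cdot y)\,dx'.
    \end{equation*}
    It is unitary.
    It carries $t\Psi$ to $\widetilde\Psi(tx,t^{-1}y)$, and $\cF\Psi$ to $\widetilde\Psi(y,x)$.
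    Thus the left side of \eqref{eq:positive} equals
    \begin{equation}\label{eq:orbital}
        \iint\Omega(x,y)\overline{\widetilde\Psi_0(x,y)}\,dx\,dy,\qquad\Omega(x,y)=\int_{F^\times}\bigl(\widetilde\Psi_0(tx,t^{-1}y)+\widetilde\Psi_0(t^{-1}y,tx)\bigr)\,d^\times t.
    \end{equation}
    The triple integral converges absolutely, since the integral of the absolute value over $(x,y)$ is $O(\min(|t|,|t|^{-1})^2)$.
    The function $\Omega$ is locally constant on the set where $x\neq0$ and $y\neq0$, and that set has full measure.

    Let $\mu(x,y)=(x_1y_1,\ x_1y_2+x_2y_1,\ x_2y_2)$ be the product of $x$ and $y$ regarded as linear forms in two variables.
    By unique factorization, a fiber of $\mu$ over a nonzero point is a single orbit of the group generated by $(x,y)\mapsto(tx,t^{-1}y)$ and $(x,y)\mapsto(y,x)$.
    So $\Omega$ is constant on such fibers.
    For a symmetric matrix $S$ of size $2$, the graph of $S$ is a Lagrangian plane, and Step 1 gives
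    \begin{equation*}
        \iint\widetilde\Psi_0(x,y)\psi(Sx\cdot y)\,dx\,dy=\int_D\Psi_0(x,Sx)\,dx=0.
    \end{equation*}
    As $S$ varies, $Sx\cdot y$ runs over all linear forms in $\mu(x,y)$.
    So the image under $\mu$ of the finite complex measure $\widetilde\Psi_0\,dx\,dy$ has Fourier transform zero, and is itself zero.
    The function $\Omega$ has countably many level sets.
    Each is open, and is the full preimage under $\mu$ of a $\sigma$-compact set.
    Hence $\widetilde\Psi_0$ has integral zero over each of them.
    Therefore \eqref{eq:orbital} vanishes, which contradicts \eqref{eq:positive}.
\end{proof}

\end{document}
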